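\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\newcommand{\define}[1]{{\bfseries\itshape #1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\form}[1]{\langle #1 \rangle}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\lab}{lab}
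\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Sums of squares and few quadrics]{Sums of squares on intersections of few quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X \subseteq \PP^n$ be a totally-real variety cut out of a variety of minimal degree by $s$ quadrics. We show that each quadratic form that is nonnegative on $X(\RR)$ is a quotient of sums of squares of degree at most $n^{C}$, where $C$ depends on $s$ alone. More generally, we obtain certificates of polynomial degree for any fixed number of inequalities that are quadratic in all but a fixed number of variables. The bounds are independent of the coefficients and require no smoothness or strict positivity.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
By Artin's theorem \cite{Art}, a nonnegative polynomial is a quotient of sums of squares, but the general bound on the degrees is a tower of five exponentials \cite{LPR}. On the algorithmic side, systems with a fixed number of quadratic constraints can be solved in polynomial time, however many variables they have \cite{Bar, GP}. This paper shows that such systems also have sum-of-squares certificates of polynomial degree.

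Let $X \subseteq \PP^n$ be a \define{totally-real} variety, meaning that $X$ is irreducible and $X(\RR)$ is Zariski dense, and let $R$ be its homogeneous coordinate ring. A \define{multiplier} for $f \in R_2$ is a nonzero homogeneous sum of squares $g \in R$ such that $fg$ is a sum of squares. For nondegenerate $X$, Blekherman, Smith, and Velasco \cite{BSV1} prove that the multiplier $1$ works for all nonnegative $f$ exactly when $X$ has minimal degree. Our main theorem controls what happens when further equations are imposed on these varieties.

\begin{theorem}
\label{thm:main}
For each $s$, there is a constant $C$ with the following property. Let $Z \subseteq \PP^n$, with $n \geq 2$, be a totally-real variety of minimal degree, possibly $\PP^n$ itself, and let $X$ be a totally-real variety cut out of $Z$ set-theoretically by $s$ real quadrics. Then every quadratic form that is nonnegative on $X(\RR)$ has a multiplier of degree at most $n^{C}$.
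\end{theorem}

\noindent
The dimension and the singularities of $X$ are unrestricted. We deduce this theorem from one about inequalities. For a list $q_1, \dotsc, q_s$ and a set $I$ of indices, write $q_I := \prod_{i \in I} q_i$.

\begin{theorem}
\label{thm:ineq}
For all $m$ and $s$, there is a constant $C$ with the following property. Let $d \geq 2$ and let $q_1, \dotsc, q_s \in \RR[y_1, \dotsc, y_m, x_1, \dotsc, x_n]$ have degree at most $d$ in $y$ and at most $2$ in $x$. If the $q_i$ are not simultaneously positive at any real point, then $\sum_I \sigma_I q_I = 0$ for some sums of squares $\sigma_I$, not all zero, of degree at most $(n+d)^{C}$.
\end{theorem}

\noindent
These are the partly quadratic systems whose Betti numbers are bounded in \cite{BPaR}. For Hilbert's seventeenth problem itself, we obtain the following.

\begin{corollary}
\label{cor:H17}
Let $f = \Phi(q_1, \dotsc, q_s)$ be nonnegative on $\RR^n$, where $\deg(q_i) \leq 2$, $\deg(\Phi) \leq d$, and $d \geq 2$. Then $f$ is a quotient of sums of squares of degree at most $(n+d)^{C}$, where $C$ depends only on $s$.
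\end{corollary}

To our knowledge, the best published bound for these statements that is independent of the coefficients is the tower of Lombardi, Perrucci, and Roy \cite{LPR}. Much better bounds are known on curves \cite{BSV2} and on surfaces \cite{BSSV}, and Coleman and Pasechnik \cite{CP} determine when a quadratic multiplier suffices on projective space. Reznick's bound \cite{Rez} holds in all dimensions, but it tends to infinity as the form acquires a real zero. In the other direction, some quartics need multipliers whose degree is linear in $n$; see \cite{BGP}. We do not obtain a polynomial bound for arbitrary quartics, because our exponent grows with $s$ (see Remark~\ref{rem:limits}).

The proof starts from Agrachev's principle that the topology of a system of quadrics is visible in the low-dimensional space of their linear combinations \cite{Agr, AL}. We express the absence of solutions as the failure of a sphere to bound in a semialgebraic set of bounded dimension. A solution would provide a bounding chain, whose coefficients are signed counts of real roots and hence signatures of trace forms. These signatures make sense for any multiplicative assignment of signs to rational functions, and we show that they still form a bounding chain as soon as the assignment obeys polynomially many instances of the rule that a sum of positive elements is positive. Therefore, no such assignment exists. Verifying this may take exponentially many case distinctions, but we merge all of them into one identity of polynomial degree.

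\subsection*{Contents of the Paper}

Section~\ref{sec:relations} fixes the conventions for degree bounds and collects the basic facts about trace forms. Section~\ref{sec:bounded} treats a bounded number of variables. In Section~\ref{sec:cases}, Proposition~\ref{pro:cases} eliminates case distinctions and Lemma~\ref{lem:enforce} lists the arguments to which we apply it. Section~\ref{sec:topology} constructs the topological obstruction and a cubical model for it. The main results are proved in Section~\ref{sec:proofs}.

\section{Relations and Trace Forms}
\label{sec:relations}

\noindent
This section introduces our certificates and shows that they survive limits and specialization. It also sets up the bookkeeping for polynomial bounds.

Let $L$ be a field containing $\RR$. A \define{relation} on $g_1, \dotsc, g_s \in L$ is an equation
\[
c_1^2 g_{I_1} + c_2^2 g_{I_2} + \dotsb + c_M^2 g_{I_M} = 0
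\]
with $M \geq 1$ and all $c_j \in L^*$. When the $g_i$ and $c_j$ are polynomials, its \define{degree} is $\max_j \deg(c_j)$. A list of real polynomials is \define{infeasible} if its members are not simultaneously positive at any real point.

\begin{observation}
\label{ob:closed}
Let $U, V \subset L$ be finite-dimensional real subspaces, and fix a norm on $V$. A tuple in $U^s$ has a relation with all $c_j \in V$ if and only if $0$ lies in the convex hull of the compact set $\{ c^2 g_I : c \in V,\ \|c\| = 1,\ I \subseteq \{1, \dotsc, s\} \}$. Hence, these tuples form a closed subset of $U^s$. By Carath\'eodory's theorem, the number of terms need not exceed one plus the dimension of their real span.
\end{observation}

\begin{lemma}
\label{lem:specialize}
Let $g_1, \dotsc, g_s \in \RR[z_1, \dotsc, z_l]$, let $\zeta \in L^l$, and set $E := \{ i : g_i(\zeta) = 0\}$. Suppose that no real point satisfies $g_i = 0$ for $i \in E$ and $g_i > 0$ for $i \notin E$. Assume that every infeasible list of the form
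\begin{equation}
\label{eq:list}
1 - \varepsilon |z|^2, \qquad g_i - \varepsilon \quad (i \notin E), \qquad 1 \pm g_i/\delta \quad (i \in E),
\end{equation}
with $\varepsilon, \delta > 0$, has a relation of degree at most $e$. Then the elements $g_i(\zeta)$ with $i \notin E$ have a relation in which each $c_j$ is the value at $\zeta$ of a real polynomial of degree at most $e$.
\end{lemma}

\begin{proof}
Let $V \subset L$ be the space of such values. Given $\varepsilon$, compactness provides a $\delta$ for which \eqref{eq:list} is infeasible. Evaluate a relation on this list at $\zeta + v$ with $v \in \RR^l$. The values $c_j(\zeta + v)$ lie in $V$, and they are nonzero for general $v$. Using Observation~\ref{ob:closed}, let $v \to 0$ and then let $\varepsilon \to 0$. The members of the list tend to $1$ or to $g_i(\zeta)$ with $i \notin E$.
\end{proof}

Throughout, we have a size parameter $N \geq 2$, which is $n+d$ in Theorem~\ref{thm:ineq}. A quantity is \define{bounded} if it is at most a constant independent of $N$, and it is \define{small} if it is at most $N^C$ with $C$ bounded. In each statement, the constants in the conclusion depend only on those in the hypotheses. In particular, the bounds are uniform over any family to which we apply the statement. The word ``small'' never refers to the magnitude of a real coefficient.

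Let $K$ be a field of rational functions over $\RR$ in any number of variables. An element of $K$ is small if it is a quotient of polynomials of small degree. A matrix, a polynomial over $K$ in a bounded number of variables, or a relation is small if its size (respectively degree, or number of terms) and its entries are small. Sums and products of a small number of small elements are small. By Cramer's rule, so are the determinant and the inverse of a small matrix, and a suitable basis for its kernel. A finite \'etale $K$-algebra is small if it is given by a basis of small cardinality with small structure constants, and an element is small if its coordinates are. After a small change of basis, such an algebra is a product of small fields. Indeed, a general real combination of the basis is a primitive element, and the factors of its characteristic polynomial are small by Gauss's lemma.

A \define{form} over a field is a nonsingular symmetric matrix, and $\form{b_1, \dotsc, b_k}$ is a diagonal one. For small forms, $B \sim B'$ means that they are congruent through a small matrix. Applying Gram--Schmidt to a general real basis shows that every small form satisfies $B \sim \form{b_1, \dotsc, b_k}$. We call $B$ \define{split} if $B \sim \form{1,-1, \dotsc, 1, -1}$. This holds whenever $B$ vanishes on a half-dimensional subspace with a small basis. For small $b$, $b'$, and $b'' := b + b'$, all nonzero, we have
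\begin{equation}
\label{eq:binary}
\form{b, b'} \sim \form{b'', b b' b''} \, .
\end{equation}
For a unit $c$ in a finite \'etale $K$-algebra, $\Tr\form{c}$ is the form $v \mapsto \Tr(c v^2)$ over $K$. This notation extends additively to diagonal forms and preserves $\sim$. Over $\RR$, the signature of $\Tr\form{c}$ is the sum of the signs of $c$ at the real points. The next lemma is the classical argument behind Petrovsky-type inequalities (cf.\ \cite{Kho}).

\begin{lemma}
\label{lem:jacobi}
Let $a$ be bounded, and let $f_1, \dotsc, f_a \in K[u_1, \dotsc, u_a]$ be small nonconstant polynomials whose leading forms have no common nontrivial zero over $\overline{K}$. Assume that their Jacobian determinant $J$ is a unit in $A := K[u]/(f_1, \dotsc, f_a)$, and set $\vartheta := \sum_i \deg(f_i) - a$. Then $A$ is small with respect to a monomial basis. If $\vartheta$ is odd, then $\Tr\form{J}$ is split. If $a = 1$ and $\vartheta$ is even, then $\Tr\form{J} \sim \form{\alpha} \oplus B$, where $\alpha$ is the leading coefficient of $f_1$ and $B$ is split.
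\end{lemma}

\begin{proof}
The leading forms are a regular sequence, so they define the associated graded ring of $A$. Its Hilbert function is symmetric and is supported in degrees $0, \dotsc, \vartheta$. Hence, the structure constants of $A$ are found by linear algebra on polynomials of degree at most $2\vartheta$, and they are small. We have $\Tr\form{J} \sim \Tr\form{1/J}$, and the Euler--Jacobi formula states that $\Tr(h/J) = 0$ whenever $\deg(h) < \vartheta$. For odd $\vartheta$, the polynomials of degree less than $\vartheta/2$ therefore give a half-dimensional subspace on which $\Tr\form{1/J}$ vanishes. For $a = 1$, the matrix of this form in the power basis is antitriangular with antidiagonal entries $1/\alpha$, which gives the last claim.
\end{proof}

\begin{observation}
\label{ob:hash}
A small number of small real polynomials in a bounded number of variables realize only a small number of sign vectors; see Chapter~7 in \cite{BPR}. Moreover, a small set $\mathcal{V} \subseteq \{\pm 1\}^t$ can be separated by few products. Regard the subsets of $\{1, \dotsc, t\}$ as a group under symmetric difference, and attach to $v \in \{\pm 1\}^t$ the character $\psi_v(J) := \prod_{j \in J} v_j$. A random subset distinguishes two given vectors with probability $1/2$. By the union bound, there is a subgroup $H$, generated by at most $1 + 2\log_2 |\mathcal{V}|$ subsets, on which the characters $\psi_v$ for $v \in \mathcal{V}$ are distinct. In particular, $|H|$ is small.
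\end{observation}

\section{Signatures in Bounded Dimension}
\label{sec:bounded}

\noindent
In this section, $K = \RR(y_1, \dotsc, y_l)$ with $l$ bounded. We need small relations in this setting, which the bound in \cite{LPR} does not supply. As in that paper, we eliminate one variable at a time by means of trace forms and Thom's lemma. Instead of constructing identities, we estimate the signatures of moment matrices, in the spirit of the dimension counts in \cite{BGP, BSV2}.

For $e \geq 1$, let $V_e \subset \RR[y]$ be the space of polynomials of degree at most $e$. Given a linear functional $\ell$ on $\RR[y]$ and a symmetric polynomial matrix $B$ of size $b$, let $\sigma_{\ell,e}(B)$ be the signature of $v \mapsto \ell(v^{\mathsf T} B v)$ on $V_e^b$, divided by $\dim V_e$. For a form over $K$, first multiply by the square of the least common denominator of its entries. For formal real combinations of forms, write $\varphi \equiv \varphi'$ if $e \, |\sigma_{\ell,e}(\varphi - \varphi')|$ has a small bound independent of $\ell$ and $e$. We may add a small number of these equivalences. We may also average arbitrarily many, provided that their bounds are uniform.

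\begin{lemma}
\label{lem:congruence}
Let $B$ and $B'$ be small forms. If $B \sim B'$, then $B \equiv B'$. We also have $B \oplus B' \equiv B + B'$, split forms are equivalent to $0$, and $B \equiv 0$ implies $B' \otimes B \equiv 0$.
\end{lemma}

\begin{proof}
Suppose that $B$ is polynomial of size $b$ and that $U$ is a nonsingular polynomial matrix of degree at most $\delta$. The real quadratic form attached to $U^{\mathsf T} B U$ on $V_{e-\delta}^b$ is isometric to the one attached to $B$ on $U V_{e-\delta}^b \subseteq V_e^b$. Restriction to a subspace changes a signature by at most the codimension, and $\dim V_{e-\delta} \geq (1 - l\delta/e) \dim V_e$. Hence, $|\sigma_{\ell,e}(U^{\mathsf T} B U) - \sigma_{\ell,e}(B)| \leq 2bl\delta/e$. After clearing denominators, this proves the first three claims. For the last, diagonalize $B'$ with polynomial entries, and note that multiplying $B$ by a polynomial $c$ amounts to replacing $\ell$ by $h \mapsto \ell(ch)$.
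\end{proof}

For $P \in K[T]$ of degree $D$ and $J \subseteq \{1, \dotsc, D\}$, let $P^{[J]}$ be the product of the derivatives $P^{(j)}$ with $j \in J$. Thom's lemma says that the signs of these derivatives distinguish the real roots of $P$. We need the following version.

\begin{lemma}
\label{lem:thom}
Let $P$ be small, and let $\tau \neq \tau'$ be small roots of $P$ in a small field extension $L$ of $K$. Assume that none of $P^{(1)}, \dotsc, P^{(D)}$ vanishes at $\tau$ or $\tau'$. For every small $c \in L^*$, we have $2^{-D} \sum_J \Tr \form{c \, P^{[J]}(\tau) P^{[J]}(\tau')} \equiv 0$.
\end{lemma}

\begin{proof}
For a small list $b_1, \dotsc, b_k$ of small elements in $L^*$, set $F(c) := 2^{-k} \sum_J \Tr\form{c \, b_J}$. If $b$ is in the list, then reindexing and removing squares gives $F(cb) \equiv F(c)$. Let $b$ and $b'$ be in the list, and let $b''$ be their product, their quotient, or their sum. If $b'' \neq 0$, then $F(cb'') \equiv F(c)$. Indeed, in the case of the sum, \eqref{eq:binary} yields
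\[
2F(c) \equiv F(cb) + F(cb') \equiv F(cb'') + F(cbb'b'') \equiv 2F(cb'') \, .
\]
Thus, appending $b''$ to the list replaces $F(c)$ by an equivalent combination. If instead $b + b' = 0$, then $2F(c) \equiv F(cb) + F(-cb) \equiv 0$. It therefore suffices to reach $0$ from the elements $\gamma_j := P^{(j)}(\tau')/P^{(j)}(\tau)$, which include $\gamma_D = 1$, by a small number of these three operations with small intermediate results.

Define the Bernstein coefficients $\beta_{j,i} \in L$, which are small, by
\[
P^{(j)}\bigl( (1-\theta)\tau + \theta \tau' \bigr) = \sum_{i=0}^{D-j} \beta_{j,i} \tbinom{D-j}{i} \theta^i (1-\theta)^{D-j-i} \, .
\]
Differentiation gives $(D-j)(\beta_{j,i+1} - \beta_{j,i}) = (\tau' - \tau) \beta_{j+1,i}$. For $j \geq 1$, set $b_{j,i} := \beta_{j,i}/\beta_{j,0}$, so that $b_{j,0} = 1$ and $b_{j,D-j} = \gamma_j$. For $0 < i < D-j$, the sums $S := \sum_{i' < i} b_{j+1,i'}$ and $S' := \sum_{i' \geq i} b_{j+1,i'}$ satisfy $(S + S') \, b_{j,i} = S' + S \gamma_j$. We compute the $b_{j,i}$ in this way for $j = D, D-1, \dotsc, 1$, stopping if a sum vanishes. If none does, then $P(\tau) = P(\tau')$ provides the vanishing sum $\sum_i b_{1,i} = 0$.
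\end{proof}

\begin{lemma}
\label{lem:zero}
If a small form $B$ has signature zero at all general real points, then $B \equiv 0$.
\end{lemma}

\begin{proof}
We use induction on the least $j$ such that $B$ is defined over $\RR(y_1, \dotsc, y_j)$. For $j = 0$, the form is split. Otherwise, set $K' := \RR(y_1, \dotsc, y_{j-1})$ and $t := y_j$. We may assume that $B$ is diagonal with entries $b_i(t)$, where $b_i \in K'[T]$ is small and squarefree. Let $B_\infty$ be the diagonal form on the leading coefficients of those $b_i$ that have even degree. For each monic irreducible $P$ dividing some $b_i$, let $\tau$ be the class of $T$ modulo $P$, and let $B_P$ be the diagonal form on the elements $b_i'(\tau)$ for which $P$ divides $b_i$. Applying Lemma~\ref{lem:jacobi} to each $(T-t) \, b_i(T)$ gives
\[
B \equiv B_\infty + \sum\nolimits_P \Tr\bigl( (t - \tau) B_P \bigr) \, ,
\]
which is an explicit form of Milnor's exact sequence (cf.\ Chapter~IX in \cite{Lam}). Over a general real point $(y_1, \dotsc, y_{j-1})$, the signature of $B_\infty$ is the mean of the signatures of $B$ at $t = \pm\infty$, and the signature of $B_P$ at a real root of $P$ is half the jump in the signature of $B$ there. Both vanish. Hence, the induction hypothesis yields $B_\infty \equiv 0$ and $\Tr\bigl(P^{[J]}(\tau) B_P\bigr) \equiv 0$ for every $J$.

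Fix $P$ and set $A := K[T]/(P)$. The algebra $A \otimes_K A$, with generators $\tau$ and $\tau'$, is the product of the diagonal copy of $A$ and some small fields $L$ in which $\tau \neq \tau'$. By Lemma~\ref{lem:congruence}, we have
\begin{align*}
0 &\equiv \Tr\form{(t-\tau) P^{[J]}(\tau)} \otimes \Tr\bigl( P^{[J]}(\tau) B_P \bigr) \\
&\equiv \Tr\bigl( (t-\tau) B_P \bigr) + \sum\nolimits_L \Tr_{L/K} \bigl( (t-\tau) P^{[J]}(\tau) P^{[J]}(\tau') B_P(\tau') \bigr) \, .
\end{align*}
Average over $J$. Lemma~\ref{lem:thom}, applied to each diagonal entry of $B_P(\tau')$, removes the last sum. Therefore, $\Tr\bigl( (t-\tau) B_P \bigr) \equiv 0$ for every $P$, and $B \equiv 0$.
\end{proof}

\begin{proposition}
\label{pro:bounded}
Let $g_1, \dotsc, g_k$ be an infeasible list of small polynomials in a bounded number of variables. If $2^k$ is small, then the list has a relation of small degree with a small number of terms.
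\end{proposition}

\begin{proof}
We may assume that no $g_i$ is zero. The diagonal form $B$ on the $2^k$ products $g_I$ has signature $\prod_i (1 + \sgn g_i) = 0$ at general real points, so $B \equiv 0$. If there is no relation of degree at most $e$, then separating $0$ from the convex hull in Observation~\ref{ob:closed} gives a functional $\ell$ with $\ell(c^2 g_I) > 0$ for all $I$ and all nonzero $c \in V_e$. Thus $\sigma_{\ell,e}(B) = 2^k$, which forces $e$ to be small. The same observation bounds the number of terms.
\end{proof}

\section{Eliminating Case Distinctions}
\label{sec:cases}

\noindent
Here $K$ is a field of rational functions over $\RR$ in arbitrarily many variables. The usual method for merging the certificates from two cases multiplies them, so the degree can double with each nested distinction; see \cite{LPR}, and see \cite{ADHS} for certificates that keep the cases apart. We show that only the number of distinct additive facts matters.

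A \define{sign character} is a homomorphism $\chi \colon K^* \to \{\pm 1\}$ with $\chi(-1) = -1$. A \define{triple} consists of three elements in $K^*$ with sum zero, and $\chi$ \define{respects} the triple if it is not constant on it. This property is unaffected by scaling the triple. The orderings of $K$ are the sign characters that respect all triples.

\begin{proposition}
\label{pro:cases}
Consider nonzero polynomials $g_1, \dotsc, g_s$ and $t \geq 2$ triples of polynomials, all of degree at most $e$. If no sign character with $\chi(g_1) = \dotsb = \chi(g_s) = 1$ respects all of these triples, then the $g_i$ have a relation of degree $O\bigl( (s + t \log t) \, e \bigr)$.
\end{proposition}

\begin{proof}
On the projective line $c_1 + c_2 + c_3 = 0$, set $\omega_1 := -2c_2c_3/(c_1^2 + c_2^2 + c_3^2)$ and define $\omega_2, \omega_3$ cyclically. At real points, we have $|\omega_j| \leq 1$ and $\omega_1 + \omega_2 + \omega_3 = 1$. Choose $M = O(\log t)$ with $6(7/8)^M \leq 1/(2t)$, and put
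\[
p_j := \frac{(1+\omega_j)^M}{\sum_{j'} (1+\omega_{j'})^M} \, , \qquad
z_j := \frac{(1+\omega_j)^M - (1-\omega_j)^M}{(1+\omega_j)^M + (1-\omega_j)^M} \, , \qquad
\eta := \frac{1}{2t} - \sum_{j} p_j (1 - z_j) \, .
\]
Since some $\omega_{j'}$ is at least $1/3$, we have $p_j \leq (7/8)^M$ wherever $\omega_j \leq 1/6$. Elsewhere, we have $1 - z_j \leq 2(5/7)^M$. Hence, $\eta \geq 0$. The functions $p_j$, $1 \pm z_j$, and $z_j/\omega_j$ are nonnegative too, and all of them have a common denominator $D$ of degree $O(M)$ without real zeroes. Because nonnegative binary forms are sums of squares, each of these functions is a sum of squares of fractions with denominator $D$. Substitute the $i$-th triple, and denote the results by $\omega_{ij}$, $p_{ij}$, $z_{ij}$, $\eta_i$, and $D_i$.

Fix $\alpha \in \{1,2,3\}^t$. A sign character that is positive on every $\omega_{i\alpha_i}$ respects every triple. By the hypothesis and linear algebra in $K^*/K^{*2}$, there are sets $I$ and $J$, depending on $\alpha$, such that $-\prod_{i \in J} \omega_{i\alpha_i} = c_\alpha^2 \, g_I$ for some $c_\alpha \in K^*$. Set $Z_\alpha := \prod_{i \in J} z_{i\alpha_i}$ and $p_\alpha := \prod_{i=1}^t p_{i\alpha_i}$. Since $\sum_j p_{ij} = 1$ for each $i$, we obtain
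\begin{equation}
\label{eq:cases}
\frac{1}{2} + \sum_{i} \eta_i + \sum_\alpha p_\alpha \Bigl( Z_\alpha - 1 + \sum_i (1 - z_{i\alpha_i}) \Bigr) + \sum_\alpha p_\alpha (-Z_\alpha) = 0 \, .
\end{equation}
The expression in large parentheses is multiaffine in the $z_{i\alpha_i}$ and is nonnegative when they all equal $\pm 1$. It is therefore a nonnegative combination of the products $\prod_i (1 \pm z_{i\alpha_i})$. Moreover, $-Z_\alpha = c_\alpha^2 \, g_I \prod_{i \in J} (z_{i\alpha_i}/\omega_{i\alpha_i})$. Hence, \eqref{eq:cases} expands into a relation on the $g_i$.

To clear denominators, let $S_i$ be the sum of the squares in the $i$-th triple. The element $c_\alpha \, g_1 \dotsb g_s \, S_1 \dotsb S_t$ is a polynomial of degree $O\bigl( (s+t)e \bigr)$, because its square is. Each term of the expansion involves at most two of our nonnegative functions for each $i$. Multiplying by the square of $g_1 \dotsb g_s \prod_i S_i D_i^2$ completes the proof.
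\end{proof}

A statement about $\chi$ is \define{enforceable} if there is a small set of small triples such that the statement holds for every sign character respecting them. A small number of enforceable statements can be enforced together. For each small form $B$, fix a small diagonalization $B \sim \form{b_1, \dotsc, b_k}$ and define $\sig_\chi(B) := \sum_i \chi(b_i)$.

\begin{lemma}
\label{lem:enforce}
Each of the following statements is enforceable.
\begin{enumerate}
\item[(a)] Given a small nonempty list of small elements in $K^*$ with sum zero: $\chi$ is not constant on the list.
\item[(b)] Given small forms $B \sim \form{b_1, \dotsc, b_k}$: we have $\sig_\chi(B) = \sum_i \chi(b_i)$.
\item[(c)] Given a small field extension $L$ of $K$, small elements $c, G_1, \dotsc, G_k \in L^*$ with $2^k$ small, a small list of small elements $g_1, \dotsc, g_s \in K^*$, and a small relation on the $G_j$ and $g_i$ together: if $\chi(g_i) = 1$ for all $i$, then $\sum_J \sig_\chi \Tr\form{c \, G_J} = 0$.
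\item[(d)] Given a small list of small nonzero polynomials $f_i$ in a fixed bounded set of variables: there is a real point at which $\sgn f_i = \chi(f_i)$ for all $i$.
\end{enumerate}
\end{lemma}

\noindent
By (b), we can enforce any small number of instances of the usual rules: $\sig_\chi$ is invariant under $\sim$, is additive, vanishes on split forms, and satisfies $\sig_\chi(gB) = \chi(g) \sig_\chi(B)$.

\begin{proof}
(a) Pass to a minimal vanishing subsum, and use the triples that relate its consecutive partial sums.

(b) This is a quantitative form of Witt's chain equivalence. Let $v_1, \dotsc, v_k$ be a small orthogonal basis for $B$, and let $w_1, \dotsc, w_k$ be a general real basis. For $i + j \leq k$, the Gram determinant $\Delta_{i,j}$ of $v_1, \dotsc, v_i, w_1, \dotsc, w_j$ is small and nonzero. Give each edge of this triangular grid the weight $\chi(\Delta \Delta')$, where $\Delta$ and $\Delta'$ sit at its ends. By the Desnanot--Jacobi identity, $\Delta_{i+1,j} \Delta_{i,j+1} - \Delta_{i,j} \Delta_{i+1,j+1}$ is a square. Thus, we can enforce that $\chi(\Delta_{i,j} \Delta_{i+1,j+1}) = 1$ implies $\chi(\Delta_{i+1,j}) = \chi(\Delta_{i,j+1})$. The two paths from $(i,j)$ to $(i+1,j+1)$ then have the same total weight; when $\chi(\Delta_{i,j} \Delta_{i+1,j+1}) = -1$, both totals are zero. Since the $\Delta_{i,k-i}$ agree up to squares, all monotone paths from $(0,0)$ to the line $i + j = k$ have the same weight. One such path gives the sum of the signs of the diagonal entries for the basis $v$, and another depends only on $w$. Apply this to both diagonalizations, with the same $w$.

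(c) Set $F(c) := \sum_J \sig_\chi \Tr\form{c \, G_J}$, and say that $b$ is neutral at $c$ if $F(cb) = F(c)$. By (b), we can enforce that a given term of the relation is neutral at a given small element. Suppose that $b'' = b + b' \neq 0$, that $b$ is neutral at $c$ and $cb'b''$, and that $b'$ is neutral at $c$ and $cb''$. From \eqref{eq:binary}, we can enforce $F(cb) + F(cb') = F(cb'') + F(cbb'b'')$, and then $b''$ is neutral at $c$.

We may assume that the relation has $M$ terms and no proper vanishing subsum. Let $b_0$ be one term, and add the others along a balanced binary tree. Each step reduces one neutrality statement to four, so there are $O(M^2)$ statements in all. Each concerns a product of $O(\log M)$ small elements. We conclude that both $-b_0$ and $b_0$ are neutral at $c$. Hence, $F(c) = F(-cb_0) = -F(cb_0) = -F(c)$.

(d) Apply Observation~\ref{ob:hash} to the set $\mathcal{V}$ of realizable sign vectors without zeroes, and let $J_1, \dotsc, J_k$ be a basis for $H$. For a character $\psi$ of $H$, consider the list of polynomials $\psi(J_j) f_{J_j}$. If $\psi$ does not come from $\mathcal{V}$, this list is infeasible. If $\psi = \psi_v$ with $v \in \mathcal{V}$, it becomes infeasible when any $-v_i f_i$ is appended. By Proposition~\ref{pro:bounded} and (a), we can enforce that each of these infeasible lists has a member on which $\chi$ is negative. Taking $\psi(J) := \chi(f_J)$ proves the claim.
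\end{proof}

\section{The Topological Obstruction}
\label{sec:topology}

\noindent
This section translates the infeasibility of a partly quadratic system into a homological statement in bounded dimension. From now on, $m$ and $s$ are bounded, $n$ and $d$ are small, and $k := m + s$.

Let $A_1(y), \dotsc, A_s(y)$ be symmetric $(n \times n)$-matrices whose entries are real polynomials of degree at most $d$ in $y \in \RR^m$, where $n \geq 3k$. Set $q_i := x^{\mathsf T} A_i(y) x$ and $A := \sum_i \lambda_i A_i(y)$. We call the system \define{admissible} if, for all $|y| \leq 1$,
\begin{itemize}
\item every unit vector $x$ makes some $q_i$ negative, and
\item for $\lambda$ in the standard simplex, each eigenvalue of $A$ has multiplicity at most $k$.
\end{itemize}

Given a real $(n \times 5k)$-matrix $\Theta$ and positive numbers $\varepsilon, \kappa, \rho$, we make the following definitions. Set $r := 10k^2$. Let $u \in \RR^a$ consist of $\lambda \in \RR^s$, $\mu \in \RR^{2k}$, the entries of a symmetric $(r \times r)$-matrix $S$, and, if necessary, one unused coordinate to make $a$ odd. Let $\Xi$ be the polynomial $(r \times n)$-matrix obtained by stacking the blocks $\Theta^{\mathsf T} \operatorname{adj}\bigl( (A - \mu_j I)^2 + \varepsilon^2 I \bigr)$ for $1 \leq j \leq 2k$. Put
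\[
P_0 := \rho^2 - |u|^2 \, , \qquad B := \Xi^{\mathsf T} S \, \Xi - A - \tfrac{\kappa}{2} I \, , \qquad h_0 := \tfrac{\kappa}{2} P_0^2 - w^{\mathsf T} S w \, ,
\]
where $w \in \RR^r$. In the space with coordinates $(y,u,w)$, consider
\begin{align*}
Y &:= \{ |y| \leq 1, \ P_0 \geq 0, \ |w|^2 \leq P_0^2 \operatorname{tr}(\Xi \, \Xi^{\mathsf T}) \} \, , \\
\cN &:= \{ \text{$P_0$, $h_0$, all $\lambda_i$, and all leading principal minors of $B$ are positive} \} \, .
\end{align*}
The ambient dimension is bounded, and both sets are defined by a small number of small polynomials. The compact set $F := Y \setminus \cN$ contains the sphere $\Sigma_y := \{y\} \times \{ |u| = \rho \} \times \{0\}$ for each $|y| \leq 1$. The reason for these definitions is that, when $|x| = 1$ and $w = P_0 \, \Xi x$, we have
\begin{equation}
\label{eq:key}
h_0 + P_0^2 \, x^{\mathsf T} B x + P_0^2 \sum\nolimits_i \lambda_i q_i = 0 \, .
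\end{equation}
Thus, if all $q_i$ were positive at $(y,x)$, then the graph of $u \mapsto P_0 \, \Xi x$ would be a disc in $F$ with boundary $\Sigma_y$.

\begin{proposition}
\label{pro:obstruction}
For an admissible system, one can choose $\Theta$, $\varepsilon$, $\kappa$, and $\rho$ so that the class of $\Sigma_y$ in $H_{a-1}(F;\QQ)$ is nonzero for all $|y| \leq 1$.
\end{proposition}

\begin{proof}
A partition of unity gives a continuous map $\Lambda(y,x)$, from the product of the unit ball and the unit sphere to the standard simplex, such that $\sum_i \Lambda_i q_i < 0$. After contracting slightly towards the barycentre, it takes values in a compact simplex $\Delta$ on which all $\lambda_i$ are positive, and $\sum_i \Lambda_i q_i < -\kappa$ for some $\kappa > 0$. The set $T := \{ |y| \leq 1\} \times \Delta$ is compact of dimension $k-1$. Let $\alpha_1 \geq \dotsb \geq \alpha_n$ be the eigenvalues of $A$ as functions on $T$. By admissibility, $\alpha_k - \alpha_{2k}$ and $\alpha_{2k} - \alpha_{3k}$ are bounded below by some $\gamma > 0$.

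Let $M$ be the square root of the positive part of $A - \max(-\kappa, \alpha_{2k}) I$, and let $\Omega \subseteq T$ be the closed set on which $\alpha_{2k} \leq -\kappa$. Every $z$ in the range of $M$ satisfies $z^{\mathsf T} A z \geq -\kappa |z|^2$. On $\Omega$, we have $M^2 - A \succeq \kappa I$. Off $\Omega$, the matrix $M$ has $k$ singular values that are at least $\sqrt{\gamma}$.

We first factor $M$ approximately through $\Xi$. Let $U$ be the sum of the eigenspaces of $A$ with eigenvalue at least $\alpha_{3k}$. Since $\dim U < 4k$, the union of these spaces over $T$ is a closed semialgebraic cone of dimension less than $5k$. For general $\Theta$, this cone meets the kernel of $\Theta^{\mathsf T}$ only at $0$. By compactness, every unit vector $v \in U$ is the orthogonal projection of some $\Theta \xi$ to $U$, with $|\xi| = O(1)$ uniformly on $T$. Set $\Gamma_j := \varepsilon^2 \bigl( (A - \alpha_j I)^2 + \varepsilon^2 I \bigr)^{-1}$ for $j \leq 2k$. If $v$ is an eigenvector for $\alpha_j$, then $\Gamma_j \Theta \xi = v + O(\varepsilon^2)$, because the eigenvalues on $U^\perp$ differ from $\alpha_j$ by at least $\gamma$. Stack the blocks $\Theta^{\mathsf T} \Gamma_j$ to form a matrix $\Xi_0$. The range of $M$ thus has an orthonormal basis of vectors $\Xi_0^{\mathsf T} \xi' + O(\varepsilon^2)$ with $|\xi'| = O(1)$. Since $\varepsilon (\Xi_0^{\mathsf T} \Xi_0 + \varepsilon I)^{-1} \Xi_0^{\mathsf T}$ has norm at most $\sqrt{\varepsilon}/2$, it follows that
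\[
M - M \, \Xi_0^{\mathsf T} (\Xi_0 \Xi_0^{\mathsf T} + \varepsilon I)^{-1} \Xi_0 = \varepsilon M (\Xi_0^{\mathsf T} \Xi_0 + \varepsilon I)^{-1} = O(\sqrt{\varepsilon})
\]
uniformly on $T$ as $\varepsilon \to 0$. At $\mu = (\alpha_1, \dotsc, \alpha_{2k})$, the matrices $\Xi_0$ and $\Xi$ differ by an invertible diagonal factor. Fixing $\varepsilon$ close to $0$, we obtain a continuous semialgebraic $(n \times r)$-matrix $E$ on $T$ such that
\begin{itemize}
\item the range of $E$ lies in the range of $M$,
\item $E$ has rank at least $k$ off $\Omega$, and
\item $B$ is positive definite on $\Omega$ when $\mu = (\alpha_1, \dotsc, \alpha_{2k})$ and $S = E^{\mathsf T} E$.
\end{itemize}
Write $u = (\lambda, u')$, and let $\phi(y,\lambda)$ be this value of $u'$, with any unused coordinate set to zero. Choose $\rho$ larger than the norm of $\bigl( \lambda, \phi(y,\lambda) \bigr)$ on $T$, and define
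\[
\cZ := \{ (y,u,w) : (y,\lambda) \in T, \ u' = \phi(y,\lambda), \ E w = 0 \} \, .
\]
The part $\cZ_\Omega$ lying over $\Omega$ is a closed set contained in $\cN$.

Next, we exhibit $\cZ$ as the zero set of a continuous map $\Psi \colon \{|y| \leq 1\} \times \RR^{a} \times \RR^r \to \RR^a$. Let $\bar\lambda$ be the point of $\Delta$ nearest to $\lambda$, let $z := E(y, \bar\lambda) w$, and set
\[
\Psi := \Bigl( \lambda - \bar\lambda + |z| \bigl( \bar\lambda - \Lambda(y, z/|z|) \bigr), \ u' - \phi(y, \bar\lambda) \Bigr) \, ,
\]
where the term involving $z$ is $0$ when $z = 0$. Suppose that $\Psi = 0$. Since $(\lambda - \bar\lambda) \cdot (\bar\lambda - \Lambda) \geq 0$, we have $\lambda = \bar\lambda$. If $z \neq 0$, then $\lambda = \Lambda(y, z/|z|)$ and $z^{\mathsf T} A z < -\kappa |z|^2$, which is impossible in the range of $M$. Hence, $\Psi^{-1}(0) = \cZ$. On $\Sigma_y$, we have $|\Psi - u| < |u|$, so $\Psi/|\Psi|$ has degree one there.

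Finally, suppose that $\Sigma_y$ bounds a rational $a$-chain in $F$, which we may take to be semialgebraic. The chain misses $\cZ_\Omega$. For each fixed value of $y$, the set $\cZ \setminus \cZ_\Omega$ has dimension at most $(s-1) + (r-k) < r$. Therefore, the translations in the $(u,w)$-directions that make the chain meet $\cZ \setminus \cZ_\Omega$ form a set of dimension less than $a + r$. A general translation close to $0$ moves the chain off $\cZ$ and preserves the degree of $\Psi/|\Psi|$ on its boundary. This is a contradiction.
\end{proof}

We now replace $F$ by a subcomplex of a cube. Given polynomials $P_1, \dotsc, P_t$ and a point $z \in Y$, let $C(z)$ be the face of $[-1,1]^t$ on which the $i$-th coordinate equals $\sgn P_i(z)$ whenever $P_i(z) \neq 0$. Ordering the free coordinates of a face orients it. For an ordered set $I \subseteq \{0, \dotsc, t\}$ of size $a$, write $\Jac(P_i : i \in I)$ for the Jacobian determinant with respect to $u$.

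\begin{lemma}
\label{lem:cube}
Make the choices in Proposition~\ref{pro:obstruction}. There are small polynomials $P_1, \dotsc, P_t \in \RR[y,u,w]$, with $t$ small, and a set of ``forbidden'' vertices of $[-1,1]^t$ with the following properties. Let $\cQ$ be the union of the faces $C(z)$, for $z \in Y$, that have no forbidden vertex.
\begin{enumerate}
\item[(a)] If $C(z)$ has a forbidden vertex, then $z \in \cN$.
\item[(b)] Suppose that no $a$ of the polynomials $P_1, \dotsc, P_t$ have a common zero on $\Sigma_y$ and that any $a-1$ of them meet transversely there. Then the cycle
\[
\sum\nolimits_{z} \sgn \Jac(P_{i_1}, \dotsc, P_{i_{a-1}}, P_0)(z) \cdot C(z) \, ,
\]
summed over the $z \in \Sigma_y$ at which $a-1$ of them, say $P_{i_1}, \dotsc, P_{i_{a-1}}$, vanish, is not a rational boundary in $\cQ$.
\end{enumerate}
The same holds, with the same forbidden vertices, for all polynomials sufficiently close to the $P_i$ on $Y$.
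\end{lemma}

\begin{proof}
We use the quantitative triangulation theorem: a compact semialgebraic set defined by $b$ polynomials of degree at most $e$ in $l$ variables has a semialgebraic triangulation described by $(be)^{2^{O(l)}}$ polynomials of degree $(be)^{2^{O(l)}}$; see \cite{SS} and Chapters~5 and~11 in \cite{BPR}. Thus, $F$ has a triangulation whose open simplices are unions of sign classes of a small list of small polynomials $f_j$.

For each sign vector $\sigma$ occurring on $F$, choose a vertex $v_\sigma$ of the simplex containing its class. As in \cite{GV}, consider the closed set
\[
N_\sigma := \{ \sigma_j f_j \geq \delta_\sigma \text{ if } \sigma_j \neq 0, \ \ -\varepsilon_\sigma \leq f_j \leq \varepsilon_\sigma \text{ if } \sigma_j = 0 \} \, ,
\]
and let $N_\sigma^\circ$ be defined by the strict inequalities. Choose the positive constants in decreasing order of the number of zeroes in $\sigma$. The part of the class of $\sigma$ not covered by the earlier open sets is compact, so it lies in $N_\sigma^\circ$ for a suitable $\delta_\sigma$. For $\varepsilon_\sigma$ close to $0$, the set $N_\sigma \cap F$ then lies in the open star of $v_\sigma$. In the end, the $N_\sigma^\circ$ cover $F$.

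Let $h$ range over the polynomials defining $\cN$. The compact sets $Y_* := Y \cap \{ \min_h h \leq \varepsilon_* \}$ decrease to $F$ as $\varepsilon_* \to 0$. Fix $\varepsilon_* > 0$ so that the $N_\sigma^\circ$ cover $Y_*$, and so that any of the $N_\sigma$ having a common point in $Y_*$ have one in $F$. Let the $P_i$ be the polynomials $\sigma_j f_j - \delta_\sigma$ and $\varepsilon_\sigma \pm f_j$ that define the $N_\sigma$, together with all $h - \varepsilon_*$. A vertex is forbidden if it is positive in every coordinate of the last kind.

For $v \in \{\pm 1\}^t$, set $Y_v := \{ z \in Y : v_i P_i(z) \geq 0 \text{ for all } i \}$, so $v$ is a vertex of $C(z)$ exactly when $z \in Y_v$. If $v$ is forbidden, then $Y_v \subseteq \cN$. Otherwise, any point of $Y_v$ lies in $Y_*$ and hence in some $N_\sigma^\circ$, which forces $Y_v \subseteq N_\sigma$; we then set $\lab(v) := v_\sigma$. Thus, $Y_v \cap F$ lies in the open star of $\lab(v)$, and non-forbidden vertices whose sets $Y_v$ have a common point have labels spanning a simplex. By compactness, these inclusions, and the emptiness of any intersection of sets $Y_v$, persist under perturbation of the $P_i$. This gives (a). Triangulating $\cQ$ without new vertices, we also obtain a simplicial map $\lab \colon \cQ \to F$.

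For (b), let $\iota \colon \Sigma_y \to [-1,1]^t$ be the map whose coordinates are the functions $P_i/\eta$ truncated at $\pm 1$. For $\eta > 0$ close to $0$, compactness and (a) show that $\iota$ maps into the $(a-1)$-skeleton of $\cQ$. They also show that $z$ lies in the open star of $\lab(v)$ for each vertex $v$ of the smallest face containing $\iota(z)$. Hence, $\lab \circ \, \iota$ is homotopic to the inclusion $\Sigma_y \subset F$, and Proposition~\ref{pro:obstruction} gives $\iota_*[\Sigma_y] \neq 0$. Computing the degree of $\iota$ over the centre of each $(a-1)$-face identifies this class, up to sign, with that of the stated cycle.
\end{proof}

\section{Certificates of Polynomial Degree}
\label{sec:proofs}

\noindent
This section combines the previous two. The main step shows that a sign character behaves enough like a solution to fill in the cycle from Lemma~\ref{lem:cube}.

\begin{proposition}
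\label{pro:admissible}
Let $K$ be the function field of $\RR^m \times \{ |x| = 1 \}$, viewed as a field of rational functions through stereographic projection. For an admissible system, the elements $q_1, \dotsc, q_s, 1 - |y|^2$ of $K$ have a relation in which every $c_j$ is small.
\end{proposition}

\begin{proof}
We may assume that no $q_i$ is zero. Let $\chi$ be a sign character that is positive on these $s+1$ elements. By Proposition~\ref{pro:cases}, it suffices to derive a contradiction from a small number of enforceable statements chosen independently of $\chi$.

\emph{Step 1: signed counts.} Take the polynomials from Lemma~\ref{lem:cube}, and define $p_i := P_i(y, u, P_0 \, \Xi x) \in K[u]$ for $0 \leq i \leq t$. Fix a small even integer $e$ exceeding all of their degrees. To each $P_i$ with $i \geq 1$, add a general real polynomial in $u$ of degree $e$ that is close to $0$. Such perturbations are Zariski dense among all perturbations over $\overline{K}$. By Bertini's theorem, any $a$ of the polynomials $p_0, \dotsc, p_t$ then satisfy the hypotheses of Lemma~\ref{lem:jacobi}, and no $a+1$ of them have a common zero. We may also assume that at most $m + a + r$ of $P_1, \dotsc, P_t$ vanish at any real point. Hence, the set $\mathcal{V}$ of all vertices of all faces $C(z)$ is small. Choose a group $H$ for $\mathcal{V}$ as in Observation~\ref{ob:hash}.

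For an ordered set $I \subseteq \{0, \dotsc, t\}$ of size $a$ and a unit $c$ in $A_I := K[u]/(p_i : i \in I)$, set
\[
\nu_I(c) := \sig_\chi \Tr \form{ c \Jac(p_i : i \in I) } \, .
\]
Let $\psi$ be a character of $H$, and let $I, I' \subseteq \{1, \dotsc, t\}$ be ordered sets of sizes $a$ and $a-1$. Define
\begin{align*}
c_I(\psi) &:= \frac{1}{2|H|} \sum_{J \in H} \psi(J) \bigl( \nu_I(p_{J \setminus I}) + \nu_I(p_0 \, p_{J \setminus I}) \bigr) \, , &
b_{I'}(\psi) &:= \frac{1}{|H|} \sum_{J \in H} \psi(J) \, \nu_{I',0}(p_{J \setminus I'}) \, .
\end{align*}
Only a small number of trace forms occur here, and we enforce that these numbers alternate under reordering. Since $a$ is odd and all degrees are even, Lemma~\ref{lem:jacobi} gives a split form for the polynomials $p_i$ with $i \in I'$, followed by either $p_0 \, p_{J \setminus I'}$ or, when it is nonconstant, $p_{J \setminus I'}$. The corresponding algebras are products of the $A_{I',i}$. Adding the two resulting equations, Lemma~\ref{lem:enforce}(b) enforces
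\[
\nu_{I',0}(p_{J \setminus I'}) + \sum_{i \in J \setminus I'} \bigl( \nu_{I',i}(p_{J \setminus (I' \cup i)}) + \nu_{I',i}(p_0 \, p_{J \setminus (I' \cup i)}) \bigr) = 0 \, .
\]
Let $\epsilon_i$ be the character with $\epsilon_i(J) = -1$ exactly when $i \in J$. Multiplying by $\psi(J)$ and averaging over $H$, we obtain
\begin{equation}
\label{eq:stokes}
b_{I'}(\psi) + \sum_{i \geq 1, \ i \notin I'} \bigl( c_{I',i}(\psi) - c_{I',i}(\psi \epsilon_i) \bigr) = 0 \, .
\end{equation}

\emph{Step 2: support.} Write $[I,v]$ for the face of the cube with free coordinates $I$ that contains the vertex $v$, normalized so that $v_i = 1$ for $i \in I$. We claim that we can enforce $c_I(\psi) = 0$ unless $\psi = \psi_v$ for some face $[I,v]$ of $\cQ$.

Suppose that there is no such face. Let $J_1, \dotsc, J_l$ be a basis for $H$ and set $G_j := \psi(J_j) P_{J_j \setminus I}$. Consider a point $z \in Y$ at which the $P_i$ with $i \in I$ vanish and all $G_j$ are positive. Because $H$ separates the vertices of $C(z)$, every free coordinate of $C(z)$ belongs to some $J_j$. It follows that $C(z) = [I,v]$ with $\psi_v = \psi$. This face is not in $\cQ$, so Lemma~\ref{lem:cube}(a) gives $z \in \cN$. In other words, for each polynomial $h$ defining $\cN$, no real point satisfies
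\[
P_i = 0 \ \ (i \in I), \quad G_j > 0, \quad P_0 > 0, \quad 1 - |y|^2 > 0, \quad P_0^2 \operatorname{tr}(\Xi \, \Xi^{\mathsf T}) - |w|^2 \geq 0, \quad -h \geq 0 \, .
\]

Let $L$ be a field factor of $A_I$, and let $\zeta := (y, u, P_0 \, \Xi x)$ be the resulting point over $L$. Write $c \in \cT$ if $c$ is a sum of a small positive number of terms, each the square of a small element in $L^*$ times a product of some of $G_j(\zeta)$, $P_0(\zeta)$, $q_i$, and $1 - |y|^2$. Apply Lemma~\ref{lem:specialize} and Proposition~\ref{pro:bounded} to the displayed system at $\zeta$. By Lagrange's identity, $P_0^2 \operatorname{tr}(\Xi \, \Xi^{\mathsf T}) - |w|^2$ evaluates to a sum of a small number of small squares. We therefore obtain $\beta_1 = h(\zeta) \beta_2$, where $\beta_1$ and $\beta_2$ are sums as in the definition of $\cT$, except that one of them may be empty, and $\beta_2$ is empty if $h(\zeta) = 0$. Hence, either $0 \in \cT$ or $h(\zeta) = \beta_1 \beta_2/\beta_2^2$ is a nonzero element of $\cT$.

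Suppose that the second alternative holds for every $h$. Gaussian elimination writes $x^{\mathsf T} B x = \sum_{j=1}^n \Delta_{j-1} \Delta_j \xi_j^2$, where the $\Delta_j$ are the leading principal minors of $B(\zeta)$, $\Delta_0 = 1$, and the $\xi_j \in L$ are small. Equation~\eqref{eq:key} then shows that $0 \in \cT$ in this case too. Thus, Lemma~\ref{lem:enforce}(c), applied to the elements $G_j(\zeta)$ and $P_0(\zeta)$ with $c$ equal to the Jacobian, enforces that $L$ contributes zero to $c_I(\psi)$. Summing over the factors $L$ proves the claim.

\emph{Step 3: the boundary.} Modulo $p_0$, we have $p_i = P_i(y,u,0)$. Consequently, the algebra $A_{I',0}$, its Jacobian, and the trace forms defining $b_{I'}(\psi)$ come from $\RR(y)$, and we may diagonalize these forms with small entries in $\RR[y]$. By Lemma~\ref{lem:enforce}(d), we can enforce that $\chi$ agrees, on all of these entries and on $1 - |y|^2$, with the signs at some real point $y_0$. The possible points form an open set, so we take $y_0$ to be general. Then $|y_0| < 1$, the sphere $\Sigma_{y_0}$ satisfies the hypothesis of Lemma~\ref{lem:cube}(b), and each $\nu_{I',0}(p_{J \setminus I'})$ is an actual sum of signs over real points of $\Sigma_{y_0}$. By orthogonality of characters and the choice of $H$, the cycle in that lemma is
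\[
\mathbf{b} := \sum\nolimits_{[I',v] \subseteq \cQ} b_{I'}(\psi_v) \, [I',v] \, .
\]

\emph{Step 4: the contradiction.} Consider the rational $a$-chain $\mathbf{c} := \sum_{[I,v] \subseteq \cQ} c_I(\psi_v) \, [I,v]$. Fix an $(a-1)$-face $[I',v]$ of $\cQ$ and an index $i \notin I'$. Because $H$ separates the vertices of $\cQ$, Step~2 shows that $c_{I',i}(\psi_v)$ can be nonzero only if $v_i = 1$ and the face obtained by freeing the $i$-th coordinate lies in $\cQ$. Similarly, $c_{I',i}(\psi_v \epsilon_i)$ can be nonzero only if $v_i = -1$ and this face lies in $\cQ$. In all cases, their difference is $v_i$ times the coefficient of that face in $\mathbf{c}$. Since $a$ is odd, the sum of these differences is the coefficient of $[I',v]$ in $\partial \mathbf{c}$. Therefore, \eqref{eq:stokes} says that $\partial \mathbf{c} = -\mathbf{b}$, contradicting Lemma~\ref{lem:cube}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
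We may assume that $n \geq 3k$, because unused variables can be added and later given general real values. Homogenize each $q_i$ to a quadratic form in $x = (x_0, \dotsc, x_n)$; the list remains infeasible. For $\varepsilon > 0$, subtract $\varepsilon |x|^2$ from every $q_i$, and add to all of them the same general quadratic form of operator norm less than $\varepsilon$. The symmetric matrices having an eigenvalue of multiplicity greater than $k$ form a set of codimension $\binom{k+2}{2} - 1 \geq k$, whereas $(y,\lambda)$ ranges over a set of dimension $k-1$. Hence, the perturbed system is admissible in the coordinates $\varepsilon y$.

Apply Proposition~\ref{pro:admissible} and clear denominators. This gives a relation of small degree, on the perturbed forms and $1 - \varepsilon^2 |y|^2$, in the ring $\RR[y,x]/(|x|^2 - 1)$. Averaging with its image under $x \mapsto -x$, we may assume that each $c_j$ is even or odd in $x$. Multiplication by powers of $|x|^2$ makes the $c_j$ and the whole relation homogeneous in $x$, so it holds in $\RR[y,x]$. Set $x_0 = 1$. Since the degree bound does not depend on $\varepsilon$, Observation~\ref{ob:closed} allows us to let $\varepsilon \to 0$.
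\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The variety $Z$ is a projective space, a quadric hypersurface, a rational normal scroll, or a cone over the Veronese surface; see \S4 in \cite{BSV1}. In the second case, replace $Z$ by $\PP^n$ and $s$ by $s+1$. In the other cases, the affine cone over $Z$ is parametrized by a real polynomial map $\pi(y,x)$ that is linear in $x$ and has degree at most $n$ in $m \leq 2$ variables $y$. For a scroll, its coordinates are $x_j y^i$ with $0 \leq i \leq d_j$. For a cone over the Veronese surface, they are $x_0 y_1^i y_2^j$ with $i + j \leq 2$, together with $x_1, \dotsc, x_{n-5}$.

Let $L := \RR(X)$, and represent the generic point of $X$ by a vector of ratios of linear forms. After a real change of coordinates on the base $\PP^m$, this vector equals $\pi(\zeta)$ for a point $\zeta$ whose coordinates are again ratios of linear forms. When $X$ lies in the vertex of $Z$, we take $y = 0$. Let $q_1, \dotsc, q_s$ cut out $X$, and let $f \in R_2$ be nonzero and nonnegative. The polynomials $q_i \circ \pi$ vanish at $\zeta$, the polynomial $f \circ \pi$ does not, and no real point satisfies $q_i \circ \pi = 0$ for all $i$ and $-f \circ \pi > 0$. Theorem~\ref{thm:ineq} applies to the lists \eqref{eq:list}, which have $2s+2$ members. Hence, Lemma~\ref{lem:specialize} gives $h - f(\pi(\zeta)) \, g = 0$, where $g$ and $h$ are sums of nonzero squares in $L$ and are not both empty. Since $X$ is totally-real, the field $L$ is formally real, so $g \neq 0$. The elements being squared are polynomials of small degree in $\zeta$, and clearing denominators yields the required multiplier.
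\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:H17}]
We may assume that $f \neq 0$. No real point satisfies $y_i - q_i(x) = 0$ for $1 \leq i \leq s$ and $-\Phi(y) > 0$. Apply Theorem~\ref{thm:ineq} and Lemma~\ref{lem:specialize} at the point $\zeta := (q_1, \dotsc, q_s, x)$ over $\RR(x)$.
\end{proof}

\begin{example}
Let $f, q_1, \dotsc, q_s$ be quadratic polynomials on $\RR^n$ such that all $q_i$ are positive at some point, and suppose that the infimum $f_*$ of $f$ on $\{q_1 \geq 0, \dotsc, q_s \geq 0\}$ is finite. Applying Theorem~\ref{thm:ineq} to the list $q_1, \dotsc, q_s, f_* - f$ gives
\[
(f - f_*) \sum\nolimits_I \sigma_I q_I = \sum\nolimits_I \sigma'_I q_I \, ,
\]
where $\sum_I \sigma_I q_I \neq 0$ and the sums of squares have degree at most $(n+2)^{C(s)}$. Thus, the exact optimal value of a quadratic program with a fixed number of constraints has a certificate of polynomial degree. For $s = 1$, the classical S-lemma provides such an identity with $\sum_I \sigma_I q_I = 1$.
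\end{example}

\begin{remark}
\label{rem:limits}
Both the triangulation and the induction in Lemma~\ref{lem:zero} take place in dimension $O\bigl( (m+s)^4 \bigr)$, so our exponent is at least exponential in $m+s$. We have not tried to optimize it. Any quartic in $n$ variables is a quadratic polynomial in $\binom{n+2}{2}$ quadrics. Therefore, a version of Corollary~\ref{cor:H17} that is also polynomial in $s$ would give a polynomial bound in Hilbert's seventeenth problem for all quartics. We do not know whether such a bound holds.
\end{remark}

\end{document}
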